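\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\Mov}{\overline{\rm Mov}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Sym}{Sym}

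\title[Primitivity and jet density]{Primitivity and jet density of birational automorphisms of Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oguiso's criterion excludes invariant fibrations for a birational automorphism $f$ of a Calabi-Yau manifold. Under a weaker hypothesis, we show that the iterates of $f$ satisfy no algebraic differential equation beyond the preservation of volume. We then remove the numerical hypothesis. Using the existence of good minimal models, we determine, up to a finite cover and an iterate, the Galois groupoid of every birational automorphism with a Zariski dense orbit on a non-uniruled projective variety.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\C$. A birational automorphism $f$ of a projective variety $X$ is {\it primitive}, in the sense of D.-Q. Zhang, if no rational fibration $X \dashrightarrow B$ with $0<\dim B<\dim X$ is $f$-equivariant. As in \cite{Og18}, a {\it Calabi-Yau manifold} is a simply connected projective manifold with $K_X\sim0$ and $H^0(\Omega^j_X)=0$ for $0<j<\dim X$. A {\it minimal Calabi-Yau variety} is a $\Q$-factorial terminal projective variety with $K_X\sim 0$ and $h^1(\sO_X)=0$.

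Oguiso \cite[Theorem 1.2]{Og18}, building on Lo Bianco \cite{LB19}, gave the following criterion for a minimal Calabi-Yau variety $X$ of dimension $\ge3$ with $\rho(X)\ge2$. If $f^*|N^1(X)_\Q$ is irreducible and movable divisors have semi-ample models, then $f$ is primitive. Kaur and Prendergast-Smith \cite{KP24} replaced irreducibility by two conditions: $f^*$ fixes no non-zero pseudo-effective class, and it stabilizes no proper rational face of the movable (or pseudo-effective) cone. In \cite{Og26}, Oguiso corrected a step of his proof and allowed one additional negative eigenvalue. The semi-ampleness hypothesis in these results follows from the recent work recalled in Remark \ref{rem1}.

A map without invariant fibrations could still preserve a foliation, a web, a connection or a structure of higher order. Our purpose is to determine all such structures. The main results are Theorems \ref{thm1} and \ref{thm2}.

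A {\it pseudo-automorphism} is a birational automorphism which is an isomorphism in codimension one. By an {\it irreducible factor} $(Y,\sigma)$ we mean a Calabi-Yau or irreducible holomorphic symplectic variety in the sense of \cite{GGK19}. Thus $Y$ is projective of dimension $n\ge2$, with canonical singularities and $K_Y\sim0$. The form $\sigma$ is a volume form or a symplectic form on $Y_\reg$, and it generates the algebra of reflexive forms on every quasi-\'etale cover of $Y$. Let $R^r(Y)$ be the variety of $r$-jets at $0$ of local biholomorphisms from $\C^n$ to $Y_\reg$ which pull $\sigma$ back to the standard form.

\begin{definition}\label{def1}
A {\it split system} is a pair
$$Y=A\times Y_1\times\dots\times Y_s\,,\qquad g=g_A\times g_1\times\dots\times g_s$$
of the following kind. Each $(Y_i,\sigma_i)$ is an irreducible factor, and $g_i$ is a pseudo-automorphism with $g_i^*\sigma_i=\sigma_i$. The map $g_A$ is an automorphism of an abelian variety $A$, and the Zariski closure $H$ of the group generated by its linear part $dg_A$ is connected. We allow $A=0$ or $s=0$. The map $g$ acts birationally on
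$$R^r(Y):=A\times H\times R^r(Y_1)\times\dots\times R^r(Y_s)\,,$$
the action on $H$ being multiplication by $dg_A$. We call $g$ {\it jet-dense} if it has a Zariski dense orbit in $R^r(Y)$ for every $r\ge1$.
\end{definition}

For $Y=Y_1$, jet density says that an algebraic partial differential equation satisfied by all iterates of $g$ is satisfied by every local biholomorphism preserving $\sigma_1$. In general, it says that the Galois groupoid of $g$ (\cite{Ma01}, \cite{CR08}) consists of all product germs which preserve each $\sigma_i$ and are affine on $A$ with linear part in $H$.

\begin{theorem}\label{thm1}
Let $X$ be a minimal Calabi-Yau variety of dimension $\ge3$ and $f\in\Bir(X)$. Assume that $f^*$ fixes no non-zero pseudo-effective class in $N^1(X)_\Q$. Then $d_1(f)>1$, and an iterate of $f$ lifts to a jet-dense split system on a quasi-\'etale cover of $X$. Moreover:
\begin{enumerate}
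\item If $X$ is a Calabi-Yau manifold, then an iterate of $f$ is jet-dense on $X$ itself. In particular $f$ is primitive, and no positive iterate of $f$ preserves a non-trivial distribution, foliation or web.
\item If $f^*|N^1(X)_\Q$ is irreducible, then $f$ is primitive.
\end{enumerate}
\end{theorem}

Here the first dynamical degree $d_1(f)$ is the spectral radius of $f^*|N^1(X)_\Q$. The hypothesis holds whenever $1$ is not an eigenvalue of $f^*$, so Theorem \ref{thm1} contains \cite[Theorem 1.2]{Og18}. It applies to the example of \cite{KP24} and to the Coxeter elements on the manifolds of Wehler type in \cite{Og26}. It also strengthens the second main result of \cite{Og18}.

\begin{corollary}\label{cor1}
On a Calabi-Yau manifold of dimension $n\ge3$ and Picard number $2$, every birational automorphism of infinite order has a jet-dense iterate. By \cite[Theorem 1.4]{Og18}, such automorphisms exist for every $n\ge3$.
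\end{corollary}

Jet density forces a Zariski dense orbit. Our second theorem shows that this necessary condition is also sufficient. Nothing is assumed about $f^*$ or about the dynamical degrees.

\begin{theorem}\label{thm2}
Let $X$ be a non-uniruled projective variety and $f\in\Bir(X)$. Then $f$ has a Zariski dense orbit if and only if there are a jet-dense split system $(Y,g)$, a generically finite dominant rational map $\gamma:Y\dashrightarrow X$ and an integer $N\ge1$ with $\gamma\circ g=f^N\circ\gamma$.
\end{theorem}

Abelian factors and products do occur, even for primitive automorphisms of Calabi-Yau manifolds \cite{Og19}. The proof also gives a geometric form of the criterion.

\begin{corollary}\label{cor2}
Let $X$ be a Calabi-Yau manifold of dimension $\ge3$. Then $f\in\Bir(X)$ satisfies the hypothesis of Theorem \ref{thm1} if and only if no prime divisor of $X$ is $f$-periodic.
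\end{corollary}

The models for these results are the classification of birational symmetries of foliated surfaces by Cantat and Favre \cite{CF03}, and Casale's computation of the Galois groupoids of rational maps of $\BP^1$ \cite{Ca06}. The invariance of the canonical class of a foliation under a pseudo-automorphism was exploited in \cite{BCK14}.

We prove Theorem \ref{thm1} in Section 2 and Theorem \ref{thm2} in Section 4. The difficulty in Theorem \ref{thm2} is that a fixed pseudo-effective class need not be nef, so abundance does not directly make it effective. Section 3 supplies a substitute, Theorem \ref{thm3}. For nef classes a stronger statement is in \cite{OAI26}. The plan of Section 3, which makes a determinant vanish along the diagonal of a $\BP^1$-bundle over $X\times X$, is not ours. We recall it from OpenAI's work on abundance, where the determinant comes from Frobenius; we use a Wronskian instead.

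\begin{remark}\label{rem1}
We use the following results.
\begin{enumerate}
\item Every projective klt $\Q$-pair $(X,\Delta)$ with $K_X+\Delta$ pseudo-effective has a good minimal model. This is a result of 2026, for which we rely on the preprints \cite{LA26}, \cite{HL26}. It is used for Theorem \ref{thm2} and Corollary \ref{cor2}. {\it Theorem \ref{thm1} and Corollary \ref{cor1} do not depend on it.}
\item On a projective manifold with pseudo-effective canonical class, every torsion-free quotient of $(\Omega^1)^{\otimes m}$ has pseudo-effective determinant \cite{CP19}.
\item A birational map has a Zariski dense orbit if and only if its invariant rational functions are constant \cite{AC08}. This property passes to iterates.
\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{thm1}.}

For an irreducible factor $Y_i$, the variety $R^r(Y_i)$ is a principal bundle over $Y_{i,\reg}$. Its group $G_i^r$ consists of the $r$-jets of germs preserving the origin and the standard form. Thus $G^1_i$ is ${\rm SL}(V_i)$ or ${\rm Sp}(V_i)$, where $V_i=\C^{\dim Y_i}$. The following facts are \cite[Theorem A, Proposition F, Theorem I]{GGK19}.
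\begin{itemize}
\item[(H1)] A holomorphic tensor on the smooth locus of a quasi-\'etale cover of $Y_i$ is parallel, and the holonomy group is Zariski dense in $G_i^1$. So the value of the tensor in any frame is fixed by $G^1_i$.
\item[(H2)] Every finite-dimensional representation of $\pi_1(Y_{i,\reg})$ has finite image.
\end{itemize}

\begin{lemma}\label{lem21}
Let $X$ be a projective variety with canonical singularities and $K_X\sim_\Q0$. Then every pseudo-automorphism $f$ of $X$ has an iterate which lifts to a split system on a quasi-\'etale cover.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.5]{HP19}, there is a quasi-\'etale cover $Y=A\times Y'\to X$, where $Y'=\prod Y_i$ is a product of irreducible factors. The map $f$ induces an outer automorphism of $\pi_1(X_\reg)$. This group is finitely generated, so it has finitely many subgroups of each index. Hence an iterate of $f$ lifts to a pseudo-automorphism $g$ of $Y$.

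The foliation $T_A$ is generated by the global vector fields, and $T_{Y'}$ is the kernel of the global $1$-forms. So $g$ preserves both, and $g=g_A\times g'$. By (H1) and the K\"unneth formula, ${\rm End}(T_{Y'})=\C^s$. Hence $g'$ permutes the foliations $T_{Y_i}$, and an iterate of $g'$ is a product of pseudo-automorphisms $g_i$. Each $g_i$ multiplies $\sigma_i$ by a root of unity \cite[Theorem 14.10]{Ue75}. A further iterate is a split system.
\end{proof}

From now on we replace each $Y_i$ by a small $\Q$-factorialization. This affects neither irreducibility nor jet density. The variety $R^r(Y)$ is a principal bundle under the connected group $G^r:=H\times\prod G_i^r$, whose action commutes with $g$.

\begin{lemma}\label{lem22}
A proper closed subgroup $S\subset G^r$ satisfies one of the following:
\begin{enumerate}
\item its image in $H$ is proper;
\item its image in $\prod G_i^1$ is proper;
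\item $r\ge2$ and, for some $i$, its image in $G_i^2$ is conjugate to $G_i^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) and (2) fail. Since $H$ is commutative and $\prod G_i^1$ is perfect, $S$ surjects onto $G^1$. Let $U$ be the unipotent kernel of $G^r\to G^1$. Its Lie algebra is $\bigoplus_i\bigoplus_{k=2}^r\mathfrak g_{i,k}$, where $\mathfrak g_{i,k}$ consists of the divergence-free, respectively Hamiltonian, vector fields on $V_i$ with homogeneous coefficients of degree $k$. These are non-trivial irreducible $G_i^1$-modules, and $[\mathfrak g_{i,2},\mathfrak g_{i,k}]=\mathfrak g_{i,k+1}$.

Thus $U/[U,U]=\bigoplus_i\mathfrak g_{i,2}$ is a sum of pairwise non-isomorphic irreducible $G^1$-modules. As $S\cap U\ne U$, the image of $S\cap U$ in this sum is a proper submodule. It therefore projects to zero in some $\mathfrak g_{i,2}$. The image of $S$ in $G_i^2=G_i^1\ltimes\mathfrak g_{i,2}$ is then a quotient of $G^1$, so its radical is central. Hence it meets $\mathfrak g_{i,2}$ trivially and is a Levi subgroup. This is (3).
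\end{proof}

\begin{proposition}\label{prop23}
Let $(Y,g)$ be a split system without periodic prime divisors. Assume that no $g_i^*$ fixes a non-zero pseudo-effective class in $N^1(Y_i)_\Q$. Then $g$ is jet-dense.
\end{proposition}

\begin{proof}
The group $G^r$ acts on the field $K$ of $g$-invariant rational functions on $R^r(Y)$. A function in $K^{G^r}$ is a $g$-invariant function on $Y$. Its poles are periodic, so it is constant. By the theorems of Weil and Rosenlicht, $K$ is therefore the function field of a homogeneous space. We obtain a $g$-invariant and $G^r$-equivariant rational map
$$R^r(Y)\dashrightarrow S\backslash G^r\,.$$
By Remark \ref{rem1}(3), we must show $S=G^r$. We exclude the cases of Lemma \ref{lem22}.

In case (1), let $H'\subset H$ be the image. We get a rational map $\theta$ from $Y$ to the affine group $H/H'$ with $(\theta\circ g)\cdot dg_A=\theta$. The finitely many prime divisors along which $\theta$ is not regular are permuted by $g$. So there are none, and $\theta$ is constant. Then $dg_A\in H'$, contrary to the definition of $H$.

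In case (2), Chevalley's theorem identifies the image of $S$ with the stabilizer of a line in a representation of $\prod G_i^1$. This line defines a $g$-invariant saturated subsheaf $\sL$ of rank one in the associated reflexive sheaf on $Y$. Let $\sL_i$ be its restriction to a general slice $Y_i\times\{{\rm pt}\}$. The class $c_1(\sL_i)$ does not depend on the slice, so it is fixed by $g_i^*$. Moreover $\sL_i$ embeds in a direct sum of reflexive tensor powers of $T_{Y_i}$. By Remark \ref{rem1}(2) on a resolution, $-c_1(\sL_i)$ is pseudo-effective, hence zero.

Since $h^1(\sO_{Y_i})=0$, the sheaf $\sL_i$ is torsion in the class group and becomes trivial on a quasi-\'etale cover. By (H1), our line is fixed by $G_i^1$. This holds for every $i$, a contradiction.

In case (3), note that $R^2(Y_i)/G_i^1$ is the affine bundle of torsion-free connections preserving $\sigma_i$. We get a $g$-invariant rational section of its pullback to $Y_\reg$. The poles of this section are periodic, so it is regular. On a slice it gives a holomorphic connection on $Y_{i,\reg}$.

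By (H1), the curvature is a $G_i^1$-equivariant map $\bigwedge^2V_i\to{\rm Lie}\,G_i^1$. It vanishes, because the target is irreducible and of larger dimension. By (H2), the tangent sheaf is then trivial on a quasi-\'etale cover of $Y_i$. But such a cover has no non-zero reflexive $1$-form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Summing over an orbit shows that no positive iterate of $f^*$ fixes a non-zero pseudo-effective rational class. In particular, $f$ has no periodic prime divisor.

The map $f^*$ preserves the lattice of Weil divisor classes. If $d_1(f)=1$, then some power $u$ of $f^*$ is unipotent by Kronecker's theorem. For an ample class $a$, the leading coefficient of the polynomial $k\mapsto u^ka$ is then a non-zero pseudo-effective rational class fixed by $u$. Hence $d_1(f)>1$.

Take $(Y,g)$ from Lemma \ref{lem21}. It has no periodic prime divisor. A non-zero pseudo-effective rational class fixed by $g_i^*$ could be pulled back to $Y$ and pushed forward to $X$, giving one fixed by an iterate of $f^*$. So $g$ is jet-dense by Proposition \ref{prop23}.

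A distribution or web invariant under an iterate of $g$ gives an invariant, $G^1$-equivariant rational map from $R^1(Y)$ to a symmetric power of a Grassmannian. This map is constant, and $G^1$ is connected. So every branch is the sum of a linear foliation of $A$ and some of the $T_{Y_i}$. If $X$ is a Calabi-Yau manifold, then $X=Y=Y_1$, and (1) follows.

For (2), suppose that $X\dashrightarrow B$ is a non-trivial equivariant fibration. By the preceding paragraph, its foliation pulls back to that of a morphism $Y\to(A/A')\times\prod_{i\in I}Y_i$, where $A'$ is an abelian subvariety. The prime divisors of $X$ which do not dominate $B$ span a non-zero $f^*$-stable subspace of $N^1(X)_\Q$. Their pullbacks have degree zero on curves in the fibers of this morphism. So the subspace is proper, contrary to irreducibility.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The map $(f^2)^*$ preserves both edges of the pseudo-effective cone, with eigenvalues $\lambda$ and $\lambda^{-1}$. If $\lambda=1$, then $f^2$ fixes an ample class, so it is an automorphism. As $H^0(T_X)=0$, it has finite order. Thus $1$ is not an eigenvalue of $f^*$, and Theorem \ref{thm1} applies.
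\end{proof}

\section{Proof of a weak non-vanishing theorem.}

The notation of this section is independent of Section 2. We write $D\preceq D'$ if $D'-D$ is pseudo-effective. We write $D=P_\sigma(D)+N_\sigma(D)$ for the divisorial Zariski decomposition \cite{Na04}.

\begin{definition}\label{def31}
Let $X$ be a normal projective variety. A linear form $\ell:N^1(X)_\Q\to\Q$ is a {\it test form} if there are a Zariski dense set $\Xi\subset X_\reg$ and irreducible curves $C_x\ni x$, for $x\in\Xi$, such that
$$\mult_x\Gamma\le\ell(\Gamma)$$
for every effective $\Q$-Cartier divisor $\Gamma$ whose support does not contain $C_x$.
\end{definition}

Test forms are non-negative on pseudo-effective classes. Intersection with a covering family of curves is a test form. A test form on $X'$ induces one on $X$ if $X'\to X$ is a generically finite surjective morphism, or if $X\dashrightarrow X'$ is a birational contraction of $\Q$-factorial varieties.

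Suppose also that every very general fiber $F$ of a fibration $X\to B$ has a test form vanishing on $P|_F$. The induced forms on $N^1(X)_\Q$ lie in a countable set, so one of them occurs for a Zariski dense set of fibers. It is a test form on $X$ vanishing on $P$.

\begin{theorem}\label{thm3}
Let $X$ be a terminal projective variety of dimension $n\ge1$ with $K_X\sim_\Q0$. Let $P\in\Mov(X)$. Assume that $P\preceq D$ for some $D\in N^1(X)_\Q$ which is not big. Then some test form vanishes on $P$.
\end{theorem}

We need three lemmas. Let $V$ be a finite-dimensional space of sections of a line bundle on a variety $Y$ of dimension $m$. Let $V_x(a)$ be the subspace of sections of multiplicity $\ge a$ at $x$, and let $\Bs_x(a)$ be its base locus. Let $\ord V$ be the largest $a$ with $V_x(a)\ne0$ for general $x$.

For a big $\Q$-divisor $M$ put $\mu(M)=\lim\frac1k\ord H^0(kM)$, over divisible $k$. This is the pseudo-effective threshold of $M$ on the blow-up of a very general point. In particular, $\mu$ is monotone for $\preceq$.

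The first lemma follows the differentiation method of \cite{EKL95} and \cite{HK03}.

\begin{lemma}\label{lem33}
Let $a\ge1$ with $2^ma\le\ord V$, and assume that a general $x$ is not isolated in $\Bs_x(a)$. Then there are an integer $b$ with $a\le b\le\ord V$ and a non-trivial rational fibration of $Y$, whose fiber $W_x$ through a general $x$ satisfies:
\begin{enumerate}
\item $W_x$ is the only component of $\Bs_x(b)$ through $x$;
\item $W_x$ is a component of $\Bs_x(2b)$, and all sections in $V_x(2b)$ have multiplicity $>b$ along $W_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $\dim_x\Bs_x(2^ia)$, for $0\le i\le m$, are non-decreasing and lie between $1$ and $m-1$. So for some $b=2^ia$, both $\Bs_x(b)$ and $\Bs_x(2b)$ have the same dimension $d$ at $x$. Let $x$ vary in a small open set $U$. In $U\times Y$, the total spaces of the two base loci have a common component $\sW$ of relative dimension $d$ which contains the diagonal.

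Let $s(x,y)$ be a local family of sections with $s(x,\cdot)\in V_x(2b)$. For $|\alpha|\le b$ we have $\partial_x^\alpha s(x,\cdot)\in V_x(b)$, so $\partial^\alpha_xs$ vanishes on $\sW$. Since $\sW$ dominates the second factor, the $x$-directions span its normal space at a general point. Hence $s$ has multiplicity $>b$ along $\sW$.

For general $(x,y)\in\sW$ we get $V_x(2b)\subset V_y(b)$, and thus $\Bs_y(b)\subset\Bs_x(2b)$. Near $y$, the right side equals the fiber $\sW_x$, which is smooth of dimension $d$. The left side has dimension $d$ at $y$, since $y$ is general in $Y$. So the two agree near $y$. This proves (1), and it shows that $W_y=W_x$ for general $y\in W_x$. The map $x\mapsto[W_x]$ to the Chow variety is the required fibration.
\end{proof}

\begin{lemma}\label{lem34}
For each $d$ there is $v_d>0$ with the following property. If $W$ is a projective manifold of dimension $d$ and $N$ is a big integral divisor with $0\preceq K_W\preceq N$, then $\vol(N)\ge v_d$.
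\end{lemma}

\begin{proof}
We reduce to Birkar's theorem \cite[Theorem 1.1]{Bi23}. It states that if $N'$ is a nef and big Weil divisor with $K\preceq N'$ on an $\epsilon$-lc projective $d$-fold, then $|m_0N'|$ is birational for some $m_0=m_0(d,\epsilon)$.

On a resolution $p:W'\to W$, write $p^*N\sim_\Q A+E$, with $A$ ample and $E\ge0$ of simple normal crossing support. Put
$$N'=2K_{W'}+p^*N-\lfloor E\rfloor\sim_\Q2\bigl(K_{W'}+\tfrac12\{E\}+\tfrac12A\bigr)\,.$$
For general $A$, the pair on the right is $\frac12$-lc and of log general type. On its minimal model \cite{BCHM10}, Birkar's theorem applies to the image of $N'$. Thus $m_0^{-d}\le\vol(N')\le\vol(2K_W+N)\le3^d\vol(N)$.
\end{proof}

\begin{lemma}\label{lem35}
For all $m$ and $\mu_0$ there is $c>0$ with the following property. Let $Y$ be a normal $\Q$-factorial projective $m$-fold with $K_Y+\Delta\equiv0$ for some $\Q$-divisor $\Delta\ge0$. Let $M$ be a nef and big $\Q$-divisor, and let $N$ be an integral Weil divisor with $0\preceq N\preceq M$. Assume that
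$$\mu(M)\le\mu_0\,,\qquad\vol(M)<c\,\mu(M)^m\,.$$
Then, for large divisible $k$, Lemma \ref{lem33} applies to $H^0(kM)$ with $b\ge2^{-m-1}k\mu(M)$. If a resolution $\tilde W$ of a very general fiber $W$ has $K_{\tilde W}\succeq0$, then $K_{\tilde W}+N|_{\tilde W}$ is not big.
\end{lemma}

\begin{proof}
Let $W\not\subset{\rm Sing}\,Y$ be a $d$-dimensional component of the base locus of a subsystem of $|kM|$ with multiplicity $\ge b$ along $W$. Cut by $m-d$ general members, each time discarding the components which do not contain $W$. Since $M$ is nef, we get
\begin{equation}\label{eq31}
(b/k)^{m-d}\,(M^d\cdot W)\le\vol(M)\,.
\end{equation}
Put $a=\lfloor2^{-m}\ord H^0(kM)\rfloor$, so that $a\ge2^{-m-1}k\mu(M)$ for large $k$. For small $c$, the case $d=0$ of \eqref{eq31} shows that $x$ is not isolated in $\Bs_x(a)$. So Lemma \ref{lem33} gives $b$ and $W$. Put $\beta=b/k$ and $d=\dim W$.

Take the log canonical threshold of $V_x(2b)$ at the generic point of $W$. This gives an effective $\Gamma\sim_\Q\lambda M$, with $\lambda\le m/\beta$, such that $W$ is an lc center of $(Y,\Delta+\Gamma)$. We use the adjunction theorem of \cite[Theorem 1.1]{FH23}, which holds for any lc center of a pair with effective boundary. On a sufficiently high resolution $\tilde W$ it gives
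$$\lambda M|_{\tilde W}\equiv K_{\tilde W}+\sum_Q(1-t_Q)Q+J\,,$$
with $J$ nef. Here $t_Q$ is the infimum, over the lc places $T$ with center $W$, of the lc threshold over the generic point of $Q$ for the sub-pair induced on $T$. Moreover $t_Q\le1$ for each prime divisor $Q$ of the normalization $W^\nu$.

We may assume $W\not\subset{\rm Supp}\,N$. For such a $Q$, let $n_Q$ be its coefficient in $N|_{\tilde W}$. We claim that
\begin{equation}\label{eq32}
\lceil n_Q\rceil-n_Q\le1-t_Q\,.
\end{equation}
Near the generic point of the image of $Q$, take the quasi-\'etale cyclic cover of $Y$ on which $N$ becomes Cartier. A component $W'$ of the preimage of $W$ is an lc center of the pulled-back pair. Let $Q'$ be a prime divisor of its normalization over $Q$, with ramification index $e$. Then $en_Q\in\Z$. Each lc place over $W'$ maps crepantly and generically finitely to an lc place over $W$. Such pullbacks preserve sub-log canonicity, so $et_Q\le t_{Q'}\le1$. This proves \eqref{eq32}.

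It follows that $K_{\tilde W}+\lceil N|_{\tilde W}\rceil\preceq(\lambda+1)M|_{\tilde W}+E$, where $E\ge0$ is exceptional over $W^\nu$. Suppose that $K_{\tilde W}\succeq0$ and that $K_{\tilde W}+N|_{\tilde W}$ is big. By Lemma \ref{lem34} and \eqref{eq31},
$$v_d\le(\lambda+1)^d(M^d\cdot W)\le(m+\mu_0)^d\,\vol(M)/\beta^m\,.$$
This is impossible for small $c$.
\end{proof}

We now prove Theorem \ref{thm3} by induction on $n$. {\it For the rest of this section, assume that no test form vanishes on $P$.}

By repeated use of \cite[Theorem 8.3]{Ka85}, we may pass to an \'etale cover $F\times T$, with $T$ abelian and $h^1(\sO_F)=0$. If $F$ is a point, then $D$ is trivial on the translates of some curve, a contradiction. If both factors have positive dimension, then $D$ is not big on the fibers of one of the projections, and induction gives a contradiction.

So we may assume that $h^1(\sO_X)=0$, that $X$ is $\Q$-factorial, and that $D$ is Cartier. Since $P$ is movable, $N_\sigma(D)\le N_\sigma(D-P)$, and hence $P\preceq P_\sigma(D)$. We may therefore assume $P=P_\sigma(D)$.

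\begin{claim}\label{cl36}
\begin{enumerate}
\item Every effective $\R$-divisor $G\succeq P$ is big.
\item If $D'\succeq P$ is a rational class and $G\ne0$ moves in a linear system without fixed components, then $D'+G$ is big.
\end{enumerate}
\end{claim}

\begin{proof}
In (1), we may replace $G$ by a multiple of its support. It is semi-ample on a good minimal model of $(X,\epsilon G)$. If it is not big, curves in the fibers give a test form vanishing on $G$, hence on $P$.

In (2), the good minimal model of $(X,\epsilon G)$ is isomorphic to $X$ in codimension one and is terminal. So we may assume that $G$ defines a fibration $X\to B$ with $\dim B>0$. If $D'+G$ is not big, then a very general fiber $F$ has positive dimension and $D'|_F$ is not big. Also $P|_F\in\Mov(F)$ and $P|_F\preceq D'|_F$. Induction gives a contradiction.
\end{proof}

The following observation will be used twice. Let $\pi:X^\circ\to X$ be the identity or a projection of $X\times X$. Let $\psi$ be a linear map from $\R$-divisors on $X$ to $\R$-divisors on $X^\circ$ which preserves effectivity. Suppose that $\psi(G)-\pi^*G$ depends only on the numerical class of $G$ and is supported on a fixed divisor. A general member of a movable class shares no component with that divisor. So $\psi(G)\ge\pi^*G$ for movable $G$, and by continuity for $G=P$. Therefore
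\begin{equation}\label{eq33}
\psi(D)=\pi^*P+\text{an effective $\R$-divisor}.
\end{equation}

Fix an ample divisor $A$. For rational $t\in(0,1]$ put
$$L=D+tA\,,\qquad\delta=\vol(L)^{1/n}\,.$$
As $D$ is not big, $\delta\to0$ when $t\to0$. Below, $c_1,c_2,\dots$ are positive constants independent of $t$.

\begin{claim}\label{cl37}
$\mu(L)\le c_1\delta$.
\end{claim}

\begin{proof}
By \cite{BCHM10}, there is a $\Q$-factorial minimal model $X\dashrightarrow X_t$ for $L$. Let $M$ and $N$ be the images of $L$ and $D$. We have $\mu(M)=\mu(L)\le\mu(D+A)$. If $\mu(L)/\delta$ is large, Lemma \ref{lem35} gives a fibration. Take a resolution $\tilde X$ with morphisms $p$, $q$ and $\varphi$ to $X$, $X_t$ and the base.

By \eqref{eq33}, the rational class $D'=p_*q^*N$ satisfies $D'\succeq P$. Let $G$ be the pullback by $\varphi$ of a very ample divisor. By Claim \ref{cl36}(2), $p_*(q^*N+G)$ is big. As $X$ is terminal, $K_{\tilde X}$ is $\Q$-linearly equivalent to an effective divisor containing every $p$-exceptional divisor. Thus $lK_{\tilde X}+q^*N+G$ is big for large $l$.

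Restrict to a very general fiber $\tilde W$. Both $K_{\tilde W}$ and $N|_{\tilde W}$ are pseudo-effective, so their sum is big. This contradicts Lemma \ref{lem35}.
\end{proof}

Subscripts $1$ and $2$ will denote pullbacks from the factors of $X\times X$. Let
$$Z=\BP\bigl(\sO(D_1)\oplus\sO(D_2)\bigr)\to X\times X\,,\qquad\Lambda=\xi+L_1+L_2\,,$$
where $\xi$ is the tautological class. The two distinguished sections $S_1$, $S_2$ satisfy $\xi\sim S_i+D_i$ and $K_Z+S_1+S_2\equiv0$. The fiberwise action of $\C^*$ gives the weight decomposition
\begin{equation}\label{eq34}
H^0(k\Lambda)=\bigoplus_{w=0}^kH^0(kL+wD)\otimes H^0(kL+(k-w)D)\,.
\end{equation}
Since $L\preceq L+sD\preceq2L$ for $0\le s\le1$, summing over the weights gives
\begin{equation}\label{eq35}
c_2\delta^{2n}\le\vol(\Lambda)\le c_3\delta^{2n}\,.
\end{equation}

\begin{claim}\label{cl38}
$\mu(\Lambda)\ge c_4\delta^{n/(n+1)}$ for small $t$.
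\end{claim}

\begin{proof}
Fix $t$, and let $k$ be large and divisible. Put $V=H^0(k\Lambda)$, $h=\dim V$ and $r=\ord V$. Over the diagonal, $Z$ is the trivial $\BP^1$-bundle. Let $\Sigma\simeq X_\reg$ be its constant section $1$. Then $\Lambda|_\Sigma=D+2L$, and the conormal bundle $N_\Sigma^*$ is an extension of $\sO$ by $\Omega^1$.

{\it Many sections vanish along $\Sigma$.} We first show that, for $k$ large independently of $i$,
\begin{equation}\label{eq36}
h^0\bigl(X_\reg,\Sym^i\Omega^1\otimes\sO(kD+2kL)\bigr)\le(4k\delta)^n\,{\rm rank}\,\Sym^i\Omega^1\,.
\end{equation}
On the ample model of $L$, with polarization $M$, let $C$ be a general complete intersection curve of members of $|lM|$, for a fixed large $l$. A neighborhood of $C$ is isomorphic to an open subset of $X_\reg$. The bundle $\Omega^1|_C$ has degree zero and is nef by Miyaoka's generic semipositivity theorem. So its symmetric powers are semistable.

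Filter the sections by their order along $C$. We have $N_C^*=\sO_C(-lM)^{\oplus(n-1)}$ and $(D+2L)\cdot C\le3M\cdot C=3l^{n-1}\delta^n$. So only orders $\le3k/l$ occur. The left side of \eqref{eq36}, divided by the rank, is therefore at most
$$(3k/l+1)^{n-1}(3kl^{n-1}\delta^n+1)\,.$$
This proves \eqref{eq36}.

We have $\sum_{i<j}{\rm rank}\,\Sym^iN_\Sigma^*\le j^{n+1}$. So vanishing to order $j$ along $\Sigma$ imposes at most $j^{n+1}(4k\delta)^n$ conditions on $V$. By \eqref{eq35}, there is an integer
\begin{equation}\label{eq37}
j\ge c_5k\delta^{n/(n+1)}
\end{equation}
such that a subspace of dimension $\ge h/2$ vanishes to order $j$ along $\Sigma$.

{\it The Wronskian.} Work over $X_\reg\times X_\reg$ and away from $S_1\cup S_2$. The map $V\otimes\sO\to J^r(k\Lambda)$ to the bundle of $r$-jets is generically injective. Its top exterior power is a non-zero $\C^*$-semi-invariant section of $\bigwedge^hJ^r(k\Lambda)\subset J^r(k\Lambda)^{\otimes h}$. This section vanishes to order at least $h(j-r)/2$ along $\Sigma$.

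The bundle $J^r(k\Lambda)$ has an equivariant filtration by subbundles. Its graded pieces are the pullbacks of $\Sym^a\Omega^1\boxtimes\Sym^{a'}\Omega^1$, with $a+a'\le r$, twisted by $k\Lambda$. Take the leading term of our section for the induced filtration. It descends to a non-zero section of
$$\bigl((\Omega^1)^{\otimes a}\otimes\sO(D')\bigr)\boxtimes\bigl((\Omega^1)^{\otimes a'}\otimes\sO(D'')\bigr)\,,$$
where $a\le hr$ and $D'=hkL+wD$ with $0\le w\le hk$. It still vanishes to order at least $h(j-r)/2$ along the diagonal. Restrict it to $X_\reg\times\{y\}$ for very general $y$. We get a non-zero section of $(\Omega^1)^{\otimes a}\otimes\sO(D')$ of multiplicity $e\ge h(j-r)/2$ at $y$.

Let $X'$ be the blow-up at $y$ of a resolution of $X$, and let $E$ be the divisor over $y$. Our section gives a non-zero map $T_{X'}^{\otimes a}\to\sO(D'-eE+E')$, with $E'$ lying over ${\rm Sing}\,X$. Since $T_{X'}\otimes K_{X'}=\Omega_{X'}^{n-1}$, Remark \ref{rem1}(2) shows that $aK_{X'}+D'-eE+E'$ is pseudo-effective. Hence
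$$e\le\mu(D')+(n-1)a\le2hk\mu(L)+(n-1)hr\,.$$
Thus $j\le4k\mu(L)+(2n-1)r$. As $r\le k\mu(\Lambda)$, the claim follows from \eqref{eq37} and Claim \ref{cl37}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm3}]
The class $\Lambda+S_1+S_2\sim_\Q3\xi+tA_1+tA_2$ has an effective representative $\Gamma$ containing neither $S_i$: take a sum of sections of the two extreme weights. For small $\epsilon$, the pair $(Z,(1-\epsilon)(S_1+S_2)+\epsilon\Gamma)$ is klt, and its log canonical class is $\epsilon\Lambda$. By \cite{BCHM10}, a minimal model program for it ends with a model $Z\dashrightarrow Z_t$. The connected group $\C^*$ acts on each step.

Let $M$ and $N$ be the images of $\Lambda$ and of $S_1+D_1\sim\xi$ on $Z_t$. Then $0\preceq N\preceq M$, and $\mu(M)=\mu(\Lambda)$ is bounded for $t\le1$. By \eqref{eq35} and Claims \ref{cl37} and \ref{cl38},
$$\vol(\Lambda)/\mu(\Lambda)^{2n+1}\to0\,,\qquad\mu(L)/\mu(\Lambda)\to0\qquad(t\to0)\,.$$
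So for small $t$, Lemma \ref{lem35} gives a fibration with $b>4k\mu(L)$. It is $\C^*$-equivariant by Lemma \ref{lem33}(1).

A very general fiber $W$ is not $\C^*$-stable. Otherwise some weight vector in \eqref{eq34} would have multiplicity $>b$ along $W$. But the multiplicity of a weight vector at a very general point is at most $\mu(kL+wD)+\mu(kL+(k-w)D)\le4k\mu(L)$.

Hence the base carries a semi-invariant rational function $u$ of weight $e>0$. Let $\tilde Z$ be a common resolution of $Z$, $Z_t$, the fibration and $u$, with morphism $q:\tilde Z\to Z_t$. Let $Y\subset\tilde Z$ be a very general level set of $u$. It is smooth and is a union of fibers. The projection $\tau:Y\to X\times X$ is generically a torsor under the group of $e$-th roots of unity.

For a $\C^*$-invariant divisor $G$ on $Z$, with image $G_t$ on $Z_t$, put
$$\psi(G)=\tfrac1e\,\tau_*\bigl(q^*G_t|_Y\bigr)\,.$$
Apply \eqref{eq33} to both projections. Since $\xi\sim S_i+D_i$, there are effective $\R$-divisors $U$ and $U'$ with
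$$\psi(\xi)\equiv P_1+U\equiv P_2+U'\,.$$
On a general slice $X\times\{y\}$, the class $\psi(\xi)$ is thus effective and dominates $P$. It is big there by Claim \ref{cl36}(1). The same holds on $\{x\}\times X$. As $h^1(\sO_X)=0$, it follows that $\psi(\xi)$ is big on $X\times X$.

The divisor $N$ is $\C^*$-invariant. So $q^*N|_Y$ is invariant under the Galois group of $\tau$, and it differs from $\tau^*\psi(\xi)$ by a $\tau$-exceptional divisor. Since $X\times X$ is terminal, $K_Y$ is $\Q$-linearly equivalent to an effective divisor containing all $\tau$-exceptional divisors. Hence $K_Y+q^*N|_Y$ is big on every component of $Y$. On a very general fiber $\tilde W\subset Y$, we find that $K_{\tilde W}\succeq0$ and that $K_{\tilde W}+N|_{\tilde W}$ is big. This contradicts Lemma \ref{lem35}.
\end{proof}

\section{Proof of Theorem \ref{thm2}.}

\begin{lemma}\label{lem41}
Let $X$ be non-uniruled, and let $f\in\Bir(X)$ have a Zariski dense orbit. Then $X$ has a projective birational model $X'$ with canonical singularities and $K_{X'}\sim_\Q0$, on which $f$ is a pseudo-automorphism without periodic prime divisors.
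\end{lemma}

\begin{proof}
By \cite{BDPP13} and Remark \ref{rem1}(1), we may assume that $X$ is a good minimal model. Then $f$ is a pseudo-automorphism. The pluricanonical representations have finite image \cite[Theorem 14.10]{Ue75}, so the dense orbit forces $K_X\sim_\Q0$.

Let $E$ be a reduced $f$-invariant divisor, and let $(X',\epsilon E')$ be a good minimal model of $(X,\epsilon E)$. The map $f$ acts on $\bigoplus_kH^0(X,kE)$ and fixes the section defining $E$. So it acts biregularly on the ample model, preserving the divisor whose pullback is $E'$. It is therefore a crepant birational self-map of $(X',\epsilon E')$.

For a projective lc pair with semi-ample log canonical class, such maps act on each space of log pluricanonical forms through a finite group \cite[Theorem 1.1]{FG14}. The dense orbit now gives $\kappa(E')=0$, so $E'=0$. Thus $X\dashrightarrow X'$ contracts exactly the components of $E$, and there are fewer than $\rho(X)$ of them. We may therefore take $E$ to be the sum of all periodic prime divisors. The resulting $X'$ is as required.
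\end{proof}

\begin{proposition}\label{prop42}
Let $(Y,\sigma)$ be a $\Q$-factorial irreducible factor, and let $g$ be a pseudo-automorphism of $Y$ without periodic prime divisors. Then $g^*$ fixes no non-zero pseudo-effective class in $N^1(Y)_\Q$.
\end{proposition}

\begin{proof}
As $h^1(\sO_Y)=0$, numerical and $\Q$-linear equivalence agree on $Y$. If $g^*$ fixed a non-zero effective rational class, it would act projectively on a complete linear system and fix one of its members. So {\it $g^*$ fixes no non-zero effective rational class}. In particular, $g$ has a Zariski dense orbit.

We first show that $g$ is primitive. Suppose not. The fibers of an equivariant fibration are not of general type, by \cite{LB19} and \cite[Proposition 2.5]{Og18}. Passing to the relative Iitaka fibration, we get a non-trivial equivariant fibration whose fibers have Kodaira dimension zero. By Remark \ref{rem1}(1) and \cite[Claim 2.2]{Og18}, it is birational to a morphism $\varphi:Y'\to B$ from a terminal minimal model.

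On a sufficiently high smooth model $B'$ of $B$, the canonical bundle formula reads
$$K_{B'}+\sum_Q(1-t_Q)Q+J\sim_\Q0\,.$$
Here $t_Q$ is the lc threshold over the generic point of $Q$, and the moduli part $J$ is $\Q$-linearly equivalent to an effective divisor \cite[Theorem 3.3]{Am05}. We may assume that each vertical prime divisor $\Gamma\subset Y'$ dominates a prime divisor $Q\subset B'$. If $m_\Gamma$ is its multiplicity over $Q$, then $m_\Gamma t_Q\le1$.

The saturated conormal sheaf $N^*$ of the fibration has determinant $\varphi^*K_{B'}+\sum(m_\Gamma-1)\Gamma$. Hence the class
$$-\det N^*\sim_\Q\varphi^*J+\sum_\Gamma(1-m_\Gamma t_Q)\Gamma$$
is effective. Its image on $Y$ is fixed by $g^*$, so it is torsion. On a quasi-\'etale cover of $Y$ we obtain a non-zero, generically decomposable reflexive form of degree $\dim B$. But no power of $\sigma$ of degree strictly between $0$ and $\dim Y$ is decomposable. Thus $g$ is primitive.

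Now suppose that $g^*$ fixes a pseudo-effective rational class $D\ne0$. It is not effective, hence not big. Let $\nu:Y^+\to Y$ be a $\Q$-factorial terminalization, and put $P=P_\sigma(\nu^*D)$. Then $P\not\equiv0$, since $D$ is not effective.

The map $g$ is a pseudo-automorphism of $Y^+$ which permutes the $\nu$-exceptional divisors, and $g^*\nu^*D-\nu^*D$ is an exceptional class. Adding an effective exceptional divisor to $\nu^*D$ does not change its positive part, and the same is then true of $g^*\nu^*D$. Hence $g^*P\equiv P$.

By Theorem \ref{thm3}, a test form on $Y^+$ vanishes on $P$. Transporting it by $g^i$, we get test forms $\ell_i$ vanishing on $P$, with sets $\Xi_i$ and curves $C_x^i$, for all $i\in\Z$. Let $K_i\subset\C(Y)$ consist of the functions which are constant on $C^i_x$ for all $x\in\Xi_i$ outside some proper closed subset. This is a proper subfield, algebraically closed in $\C(Y)$.

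The field $\bigcap_iK_i$ is $g$-stable, so it equals $\C$ by primitivity. Comparing transcendence degrees, we find a finite set $I$ with $\bigcap_{i\in I}K_i=\C$.

Since $P=P_\sigma(P)\not\equiv0$, there is a divisor $A$ such that the dimension of $V_k=H^0(Y^+,\lfloor kP\rfloor+A)$ tends to infinity with $k$ \cite[V.1.11, V.1.12]{Na04}. So $\ord V_k\to\infty$. On the other hand, there is an integer $a$ with $\ell_i(\lfloor kP\rfloor+A)<a$ for all $k$ and all $i\in I$. Thus the base locus $\Bs_x(a)$ for $V_k$ contains $C^i_x$ whenever $i\in I$ and $x\in\Xi_i$.

For large $k$, Lemma \ref{lem33} applies on $Y^+_\reg$. It gives a non-trivial fibration with $C_x^i\subset W_x$ for all $i\in I$ and all $x\in\Xi_i$ outside a proper closed subset. The function field of its base lies in $\bigcap_{i\in I}K_i=\C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
If $(Y,g)$ exists, then $g$ has a Zariski dense orbit, and so does $f$. Conversely, let $f$ have a Zariski dense orbit. Lemmas \ref{lem41} and \ref{lem21} give a split system $(Y,g)$ without periodic prime divisors which lifts an iterate of $f$. No $g_i$ has a periodic prime divisor. By Propositions \ref{prop42} and \ref{prop23}, $g$ is jet-dense.
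\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The sum over the orbit of a periodic prime divisor is a fixed non-zero effective class. The converse is Proposition \ref{prop42}, because a Calabi-Yau manifold is an irreducible factor.
\end{proof}

\end{document}
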